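\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Bu}{\boldsymbol{u}}
\newcommand{\BU}{\boldsymbol{U}}
\newcommand{\Bv}{\boldsymbol{v}}
\newcommand{\Bw}{\boldsymbol{w}}
\newcommand{\Bb}{\boldsymbol{b}}
\newcommand{\Be}{\boldsymbol{e}}
\newcommand{\Bx}{\boldsymbol{x}}
\newcommand{\Ps}{\boldsymbol{\Psi}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Flows between rotating cylinders]{Liouville-type theorems and global stability for axisymmetric Navier-Stokes flows between rotating cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study axisymmetric viscous flows between two infinite coaxial rotating cylinders. Let $\eta$ be the ratio of the inner to the outer radius, and $\mu$ the ratio of the outer to the inner angular velocity. Suppose that $\eta^2\le\mu<1+\eta^2$, a range containing the whole quasi-Keplerian regime. We prove that the Couette flow is the only bounded steady solution with zero axial flux, and that it attracts every axially periodic solution exponentially. Neither the Reynolds number nor the size of the solution is restricted. The lower bound on $\mu$ is Rayleigh's criterion, and it is sharp. The proof rests on a Saint-Venant type estimate for a non-quadratic energy, in which the work of the centrifugal force cancels exactly.
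\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the steady incompressible Navier-Stokes system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&-\Delta\Bu+(\Bu\cdot\nabla)\Bu+\nabla P=0&&\text{in }\Omega,\\
&\nabla\cdot\Bu=0&&\text{in }\Omega,
\end{aligned}\right.
\end{equation}
in the region between two coaxial cylinders,
\[
\Omega=\Sigma\times\mathbb R,\qquad
\Sigma=\{(x_1,x_2):\ r_1^2<x_1^2+x_2^2<r_2^2\},\qquad 0<r_1<r_2 .
\]
The cylinders turn with angular velocities $\omega_1>0$ and $\omega_2$. In cylindrical coordinates $(r,\theta,z)$, the no-slip boundary conditions and the axial flux are
\begin{equation}\label{BC}
\Bu=\omega_ir_i\Be_\theta\quad\text{at } r=r_i\ (i=1,2),
\end{equation}
\begin{equation}\label{flux}
\int_\Sigma u^z\,dx_1dx_2=\Phi .
\end{equation}
The viscosity equals one, so $\omega_1$ plays the role of the Reynolds number. Put
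\[
\eta=r_1/r_2,\qquad \mu=\omega_2/\omega_1 .
\]
Problem \eqref{NS}--\eqref{flux} has the Couette-Poiseuille solution
\begin{equation}\label{base}
\BU=\Big(Ar+\frac Br\Big)\Be_\theta+W(r)\Be_z,\qquad
A=\omega_1\frac{\mu-\eta^2}{1-\eta^2},\qquad
B=\omega_1r_1^2\frac{1-\mu}{1-\eta^2}.
\end{equation}
Here $W$ vanishes at $r_1$ and $r_2$, has flux $\Phi$, and $\Delta W$ is constant. We call the corresponding pressure $P_0$. For $\Phi=0$ one has $W=0$, and $\BU$ is the Couette flow.

Rayleigh \cite{Ray} argued that a rotating inviscid fluid is stable to axisymmetric disturbances when the square of its angular momentum increases outwards. For the Couette flow this means $\mu\ge\eta^2$. Synge \cite{Syn} confirmed the criterion for the \emph{linearized} viscous problem at all Reynolds numbers. For $0\le\mu<\eta^2$, on the other hand, the steady vortices observed by Taylor \cite{Tay} bifurcate from the Couette flow, as was proved by Velte \cite{Vel} and Yudovich \cite{Yud}.

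Linear stability does not exclude steady states or persistent motions of finite amplitude. It is therefore a classical question whether Rayleigh's criterion also governs axisymmetric disturbances of \emph{arbitrary size}. Serrin's energy method \cite{Ser} handles arbitrary disturbances, but only when $|\omega_1-\omega_2|$ is small. Joseph and Hung \cite{JH} (see also \cite{Jos}) obtained a nonlinear version of Synge's theorem from a weighted energy, for disturbances of restricted size. For inviscid swirling flows, nonlinear stability was studied by Szeri and Holmes \cite{SH} with the energy-Casimir method of Arnold \cite{Arn}. The quasi-Keplerian regime $\eta^2<\mu<1$ has received particular attention as a laboratory model of accretion disks; see \cite{JBSG,PL}.

For steady flows the question is a Liouville-type problem. Kozono, Terasawa and Wakasugi \cite{KTW} showed that a bounded axisymmetric solution in $\Omega$ is of the form \eqref{base} under smallness assumptions on the velocity. In other geometries, several Liouville-type theorems are known without smallness. Bang, Gui, Wang and Xie \cite{BGWX} treated axisymmetric flows in a slab, and Han, Wang and Xie \cite{HWX} treated layers of growing width. Very recently, Sha, Wang and Xie \cite{SWX} proved that a bounded axisymmetric flow in a circular pipe is the Hagen-Poiseuille flow if its axial velocity does not change sign. We know of no earlier uniqueness or global stability theorem for differentially rotating cylinders that allows both large Reynolds numbers and large solutions.

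We prove such theorems here. A flow is axisymmetric if its components $u^r,u^\theta,u^z$ do not depend on $\theta$. All solutions below are smooth up to the cylinders. Let $\lambda$ be the first Dirichlet eigenvalue of $-\Delta$ in $\Sigma$. Our standing assumptions are
\begin{equation}\label{range}
\eta^2\le\mu<1+\eta^2
\end{equation}
and
\begin{equation}\label{smallflux}
\max_{[r_1,r_2]}|W'|\le\lambda .
\end{equation}
Condition \eqref{smallflux} says that $|\Phi|\le\Phi_0$, where $\Phi_0>0$ depends only on the radii. In particular, it holds for the Couette flow.

The first result is the Liouville-type theorem.

\begin{theorem}\label{th1}
Assume \eqref{range} and \eqref{smallflux}, and let $\Bu$ be an axisymmetric solution of \eqref{NS}--\eqref{flux}. Then $\Bu\equiv\BU$ under either of the following conditions.

(a) The velocity grows sublinearly:
\[
\lim_{|z|\to\infty}|z|^{-1}\sup_{r_1\le r\le r_2}|\Bu(r,z)|=0 .
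\]

(b) The Dirichlet integral satisfies
\[
\lim_{L\to\infty}L^{-3}\int_{\Sigma\times(-L,L)}|\nabla\Bu|^2\,d\Bx=0 .
\]
\end{theorem}

\begin{remark}
Every bounded solution satisfies (a), and $\omega_1$ is arbitrary. The range \eqref{range} contains the Rayleigh line $\mu=\eta^2$ and the whole quasi-Keplerian regime, including the Keplerian ratio $\mu=\eta^{3/2}$.
\end{remark}

\begin{remark}
The Taylor vortices of \cite{Vel,Yud} are bounded and axisymmetric and have zero flux. Hence, for $0\le\mu<1+\eta^2$, the Couette flow is the only such steady solution for every $\omega_1$ \emph{if and only if} Rayleigh's criterion holds.
\end{remark}

\begin{remark}
Rayleigh's criterion also holds for $\mu\ge1+\eta^2$, and when only the outer cylinder rotates. We do not settle these cases, because the weight in \eqref{defD} below may then change sign. We make no claim about flows that are not axisymmetric.
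\end{remark}

The second result is a Saint-Venant principle. It shows that the influence of an end cap decays along the axis, whatever conditions are imposed on the cap.

\begin{theorem}\label{th2}
Assume \eqref{range}, \eqref{smallflux} and $\mu>\eta^2$. Let $\Bu$ be a bounded axisymmetric solution of \eqref{NS}--\eqref{flux} in the half cylinder $\Sigma\times(0,\infty)$. Then there are constants $C,\sigma>0$ such that
\[
|\Bu-\BU|\le Ce^{-\sigma z}\qquad\text{for } z>0 .
\]
\end{theorem}

The third result concerns the unsteady system
\begin{equation}\label{NSt}
\partial_t\Bu-\Delta\Bu+(\Bu\cdot\nabla)\Bu+\nabla P=0,\qquad \nabla\cdot\Bu=0 .
\end{equation}

\begin{theorem}\label{th3}
Assume \eqref{range} and \eqref{smallflux}, and let $\Bu$ be an axisymmetric solution of \eqref{NSt} and \eqref{BC}.

(a) Suppose that $\Bu$ is defined for $t\ge0$, and that $\Bu$ and $P-P_0$ have period $\ell$ in $z$. Then
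\begin{equation}\label{decay}
\|\Bu(t)-\BU\|_{L^2(\Sigma\times(0,\ell))}\le Ce^{-\kappa t},
\end{equation}
where $\kappa>0$ depends only on $r_1,r_2,\mu$, and $C$ depends on the solution. If $\omega_1r_1^2\le ru^\theta\le\omega_2r_2^2$ at $t=0$, one may take $C=C_*\|\Bu(0)-\BU\|_{L^2(\Sigma\times(0,\ell))}$, with $C_*$ depending only on $r_1,r_2,\mu$.

(b) Suppose that $\Bu$ is defined for $t\le0$ and satisfies \eqref{flux}, and that $\Bu$, $\nabla\Bu$ and $\nabla P$ are bounded on $\Omega\times(-\infty,0]$. Then $\Bu\equiv\BU$.
\end{theorem}

\begin{remark}
Since $\Omega$ stays away from the axis, axisymmetric solutions exist globally for data of any size \cite{Lad}. Thus (a) is a global stability theorem, with a rate independent of the Reynolds number, the period and the data. It shows that in the quasi-Keplerian regime no axisymmetric periodic disturbance of the Couette flow can sustain itself.
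\end{remark}

Let us describe the method. We follow the scheme of \cite{HWX}, which builds on \cite{BGWX,LS}. The energy is localized, and the pressure is removed by the Bogovskii map, which is available because the perturbation has zero flux. This leads to a Saint-Venant type inequality that forces the Dirichlet integral of a nontrivial solution to grow at a definite rate.

With the kinetic energy, this scheme fails at large Reynolds numbers, since the rotating walls produce a bulk term of size $|B|$ that has no sign. We replace the kinetic energy of the swirl by a non-quadratic function $\cH$ of the angular momentum, chosen so that this term cancels. Functionals of this energy-Casimir type are known for inviscid flows \cite{Arn,SH}. The idea of using, in a viscous Liouville problem, a multiplier obtained by inverting the laminar profile was suggested to us by \cite{SWX}, where the stream function is inverted. The new point is that the viscous dissipation of $\cH$ is exactly a weighted square, at every amplitude (Lemma \ref{lem:identity}). A first Saint-Venant estimate confines the angular momentum between its wall values, and this makes the weight positive. A second one then gives Theorem \ref{th1}.

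Section \ref{sec2} contains the auxiliary lemmas and the basic identity. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{sec3}, and Theorem \ref{th3} in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

From now on \eqref{range} and \eqref{smallflux} are in force, so that $A\ge0$. Write
\[
\Bb=u^r\Be_r+u^z\Be_z,\qquad \Gamma=ru^\theta,\qquad \Gamma_0=Ar^2+B,\qquad \Gamma_i=\omega_ir_i^2\quad(i=1,2),
\]
\[
\Bw=\Bu-\BU,\qquad \Bv=\Bb-W\Be_z,\qquad \Pi=P-P_0 .
\]
Then $0<\Gamma_1\le\Gamma_2$. The field $\Bv$ is the meridional part of $\Bw$, and both vanish on the cylinders. For an axisymmetric solution of \eqref{NSt}, the fields $\Bb$ and $\Bv$ are divergence free, and
\begin{align}
&\partial_t\Bv+(\Bb\cdot\nabla)\Bv+v^rW'\Be_z-\Delta\Bv+\nabla\Pi=\frac{\Gamma^2-\Gamma_0^2}{r^3}\,\Be_r,\label{eqv}\\
&\partial_t\Gamma+\Bb\cdot\nabla\Gamma=\Delta\Gamma-\frac2r\,\partial_r\Gamma .\label{eqG}
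\end{align}
Here $\Delta$ is the Laplacian of $\mathbb R^3$. Steady solutions are included as a special case.

Let $D_a=\Sigma\times(a-1,a)$. A function $g$ that vanishes on the cylinders satisfies
\begin{equation}\label{PS}
\lambda\int_\Sigma g^2\le\int_\Sigma|\nabla g|^2\ \ \text{for each }z,\qquad
\|g\|_{L^q(D_a)}\le C\|\nabla g\|_{L^2(D_a)}\ \ (1\le q\le6).
\end{equation}
The letter $C$ denotes constants that do not depend on $a$ or on the cut-off parameters.

We use Bogovskii's theorem \cite{Bog} (see \cite[Section III.3]{Gal}) in the following form. The constant does not depend on $a$, since the domains $D_a$ are translates of each other.

\begin{lemma}\label{lem:Bog}
If $g\in L^2(D_a)$ has mean zero, there is $\Ps\in H^1_0(D_a;\mathbb R^3)$ with $\nabla\cdot\Ps=g$ and $\|\nabla\Ps\|_{L^2(D_a)}\le C\|g\|_{L^2(D_a)}$.
\end{lemma}

The next lemma is the standard growth alternative of \cite{LS,BGWX}.

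\begin{lemma}\label{lem:ode}
Let $y\in C^1([2,\infty))$ be nonnegative and nondecreasing, and suppose that $y\le C\big(y'+(y')^{3/2}\big)$. Then either $y\equiv0$ or $\liminf_{L\to\infty}L^{-3}y(L)>0$.
\end{lemma}

\begin{proof}
If $y(L_0)>0$, then $y'$ has a positive lower bound on $[L_0,\infty)$. Hence $y\le C(y')^{3/2}$ there, so $(y^{1/3})'$ also has a positive lower bound.
\end{proof}

In the next two lemmas, $\varphi=\varphi(z)$ is a Lipschitz function with compact support, and integrals are taken over $\Omega$. If $\Bu$ and $\Pi$ are periodic in $z$, the same proofs apply with $\varphi\equiv1$ and with integrals over one period.

\begin{lemma}\label{lem:h}
Let $h=(\Gamma-\Gamma_2)^+$ or $h=(\Gamma_1-\Gamma)^+$. For $p\ge2$,
\begin{equation}\label{eqh}
\frac d{dt}\int h^p\varphi+p(p-1)\int h^{p-2}|\nabla h|^2\varphi=\int\big(h^pu^z-ph^{p-1}\partial_zh\big)\varphi' .
\end{equation}
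\end{lemma}

\begin{proof}
Multiply \eqref{eqG} by $\pm ph^{p-1}\varphi$ and integrate by parts, noting that $h=0$ on the cylinders. The last term of \eqref{eqG} contributes nothing, since
\[
\int\frac2r\,\partial_r(h^p)\,\varphi\,d\Bx=4\pi\int\varphi\int_{r_1}^{r_2}\partial_r(h^p)\,dr\,dz=0 .\qedhere
\]
\end{proof}

We now introduce the modified energy. Suppose first that $A>0$, and define
\begin{equation}\label{deff}
\beta=\frac BA,\qquad f=\frac{\Gamma-B}{Ar^2}.
\end{equation}
Then $f=1$ on the cylinders, and $w^\theta=Ar(f-1)$. The quantity $r^2f$ is the square of the radius at which $\BU$ has angular momentum $\Gamma$. In particular,
\begin{equation}\label{equiv}
\Gamma_1\le\Gamma\le\Gamma_2\quad\Longleftrightarrow\quad r_1^2\le r^2f\le r_2^2 .
\end{equation}
The number $\beta$ depends only on $r_1,r_2,\mu$. By \eqref{base} and \eqref{range},
\[
A(r_1^2+\beta)=\Gamma_1>0,\qquad
A(r_1^4+\beta r_2^2)=\omega_1r_1^2r_2^2\,(1+\eta^2-\mu)>0 .
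\]
We can therefore fix $\delta\in(0,r_1^2)$, depending only on $r_1,r_2,\mu$, such that
\begin{equation}\label{delta}
s+\beta>0\quad\text{and}\quad s^2+\beta r^2>0\qquad\text{for all } s\ge r_1^2-\delta,\ \ r\in[r_1,r_2].
\end{equation}
We call $\Bu$ \emph{admissible} on a set if $r_1^2-\delta\le r^2f\le r_2^2+\delta$ there. For admissible $\Bu$, put
\[
\cH(r,f)=A^2\Big[\frac{r^2}2(f-1)^2+\beta\,(f-1-\log f)\Big],\qquad
m=\partial_f\cH=A^2(r^2f+\beta)\frac{f-1}f ,
\]
and define
\begin{align}
\cE&=\tfrac12|\Bv|^2+\cH,\label{defE}\\
\cD&=|\nabla\Bv|^2+W'v^rv^z+A^2\Big(r^2+\frac\beta{f^2}\Big)|\nabla f|^2,\label{defD}\\
\cF&=\cE u^z+\Pi v^z-\Bv\cdot\partial_z\Bv-m\,\partial_zf .\label{defF}
\end{align}
If $A=0$, then $\Gamma_1=\Gamma_2=B$. In this case we call $\Bu$ admissible if $\Gamma\equiv B$, and we omit the terms containing $f$ from \eqref{defE}--\eqref{defF}. In both cases, $\Gamma_1\le\Gamma\le\Gamma_2$ implies admissibility.

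\begin{lemma}\label{lem:identity}
If $\Bu$ is admissible on $\Sigma\times\operatorname{supp}\varphi$, then
\begin{equation}\label{identity}
\frac d{dt}\int\cE\varphi+\int\cD\varphi=\int\cF\varphi' .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying \eqref{eqv} by $\varphi\Bv$ gives
\begin{equation}\label{idv}
\begin{split}
&\frac d{dt}\int\frac12|\Bv|^2\varphi+\int\big(|\nabla\Bv|^2+W'v^rv^z\big)\varphi\\
&\qquad=\int\frac{\Gamma^2-\Gamma_0^2}{r^3}\,v^r\varphi+\int\Big(\frac12|\Bv|^2u^z+\Pi v^z-\Bv\cdot\partial_z\Bv\Big)\varphi' .
\end{split}
\end{equation}
If $A=0$, then $\Gamma=\Gamma_0$, and this is \eqref{identity}.

Let $A>0$. Inserting $\Gamma=Ar^2f+B$ into \eqref{eqG}, we obtain
\[
\partial_tf+\Bb\cdot\nabla f=\Delta f+\frac2r\,\partial_rf-\frac{2v^r}r\,f .
\]
The derivative of $\cH$ with respect to $r$ at fixed $f$ is $A^2r(f-1)^2$. Hence
\[
(\partial_t+\Bb\cdot\nabla)\cH=m\Big(\Delta f+\frac2r\,\partial_rf\Big)+\Big[A^2r(f-1)^2-\frac{2fm}r\Big]v^r .
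\]
Since $\Gamma-\Gamma_0=Ar^2(f-1)$ and $fm=A\Gamma(f-1)$, the expression in square brackets equals
\[
\frac{(\Gamma-\Gamma_0)^2-2\Gamma(\Gamma-\Gamma_0)}{r^3}=-\frac{\Gamma^2-\Gamma_0^2}{r^3}.
\]
For the viscous term, write $m=A^2\big[r^2(f-1)+\beta(1-f^{-1})\big]$. Then
\[
\nabla m=A^2\Big(r^2+\frac\beta{f^2}\Big)\nabla f+2A^2r(f-1)\Be_r ,
\]
and therefore
\[
-\nabla m\cdot\nabla f+\frac2r\,m\,\partial_rf=-A^2\Big(r^2+\frac\beta{f^2}\Big)|\nabla f|^2+\frac{2A^2\beta}r\,\partial_r(f-1-\log f).
\]
The last term has integral zero with respect to $r\,dr$, because $f=1$ on both cylinders. As $m$ vanishes there, integration by parts yields
\begin{equation}\label{idH}
\begin{split}
&\frac d{dt}\int\cH\varphi+\int A^2\Big(r^2+\frac\beta{f^2}\Big)|\nabla f|^2\varphi\\
&\qquad=-\int\frac{\Gamma^2-\Gamma_0^2}{r^3}\,v^r\varphi+\int\big(\cH u^z-m\,\partial_zf\big)\varphi' .
\end{split}
\end{equation}
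The sum of \eqref{idv} and \eqref{idH} is \eqref{identity}.
\end{proof}

\begin{lemma}\label{lem:coercive}
There are constants $c_0,C_0>0$, depending only on $r_1,r_2,\mu$, such that on every cross section on which $\Bu$ is admissible,
\begin{gather}
c_0|\Bw|^2\le\cE\le C_0|\Bw|^2,\qquad
\int_\Sigma\cD\ge c_0\int_\Sigma|\nabla\Bw|^2,\label{coer}\\
|\cF-\Pi w^z|\le C_0\big(|\Bw|^2|u^z|+|\Bw||\partial_z\Bw|\big).\label{Fbound}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{smallflux} and \eqref{PS},
\begin{equation}\label{Wabs}
\int_\Sigma|W'v^rv^z|\le\frac\lambda2\int_\Sigma|\Bv|^2\le\frac12\int_\Sigma|\nabla\Bv|^2 .
\end{equation}
If $A=0$, then $\Bw=\Bv$ and the lemma follows.

Let $A>0$. We have
\[
\cH=A^2\int_1^f\frac{r^2g+\beta}g\,(g-1)\,dg,\qquad
r^2+\frac\beta{f^2}=r^2\,\frac{(r^2f)^2+\beta r^2}{(r^2f)^2}.
\]
For $g$ between $1$ and $f$, the number $r^2g$ lies in $[r_1^2-\delta,r_2^2+\delta]$. By \eqref{delta} and compactness, both $(r^2g+\beta)/g$ and $r^2+\beta f^{-2}$ lie between positive constants that depend only on $r_1,r_2,\mu$. Since $w^\theta=Ar(f-1)$, it follows that $\cH$ is comparable to $|w^\theta|^2$, and that $|m\,\partial_zf|$ is bounded by a multiple of $|w^\theta||\partial_zw^\theta|$. This proves \eqref{Fbound} and the first part of \eqref{coer}.

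Finally, $|\nabla(w^\theta\Be_\theta)|^2$ is bounded by a multiple of $A^2\big(|\nabla f|^2+(f-1)^2\big)$. Applying \eqref{PS} to $f-1$ and using \eqref{Wabs} gives the second part of \eqref{coer}.
\end{proof}

\section{Steady flows}\label{sec3}

In this section $\Bu$ solves \eqref{NS}--\eqref{flux}. Thus
\begin{equation}\label{eqw}
-\Delta\Bw+(\Bu\cdot\nabla)\Bw+(\Bw\cdot\nabla)\BU+\nabla\Pi=0,\qquad \int_\Sigma w^z=0 .
\end{equation}
We first estimate the flux terms on a slice.

\begin{lemma}\label{lem:slice}
Let $X=\|\nabla\Bw\|_{L^2(D_a)}$. Then
\begin{equation}\label{press}
\Big|\int_{D_a}\Pi w^z\Big|\le C\big(X+\|\Bw\|_{L^2(D_a)}+\|\Bw\|_{L^4(D_a)}^2\big)\|\Bw\|_{L^2(D_a)} .
\end{equation}
If $\Bu$ is admissible on $D_a$, then also
\begin{equation}\label{Fslice}
\Big|\int_{D_a}\cF\Big|\le C(X^2+X^3).
\end{equation}
\end{lemma}

\begin{proof}
Since $w^z$ has mean zero on $D_a$, Lemma \ref{lem:Bog} gives $\Ps\in H^1_0(D_a;\mathbb R^3)$ with $\nabla\cdot\Ps=w^z$ and $\|\nabla\Ps\|_{L^2}\le C\|\Bw\|_{L^2}$. By \eqref{eqw},
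\[
\int_{D_a}\Pi w^z=-\int_{D_a}\nabla\Pi\cdot\Ps
=\int_{D_a}\Big[\nabla\Bw:\nabla\Ps-(\Bu\cdot\nabla)\Ps\cdot\Bw+(\Bw\cdot\nabla)\BU\cdot\Ps\Big].
\]
As $|\Bu|\le C+|\Bw|$, this implies \eqref{press}. Estimate \eqref{Fslice} follows from \eqref{press}, \eqref{Fbound} and \eqref{PS}.
\end{proof}

\subsection{The infinite cylinder}
For $L\ge2$, define
\[
\varphi_L(z)=\min\{1,(L-|z|)^+\},\qquad Y(L)=\int_\Omega|\nabla\Bw|^2\varphi_L\,d\Bx .
\]
The derivative $\varphi_L'$ equals $-1$ on $D_L$ and $1$ on $D_{1-L}$, and it vanishes elsewhere. Moreover,
\[
Y'(L)=\int_{D_L\cup D_{1-L}}|\nabla\Bw|^2\,d\Bx .
\]

\begin{proof}[Proof of Theorem \ref{th1}]
We argue in three steps.

\emph{Step 1. Growth of the Dirichlet integral.} We claim that
\begin{equation}\label{oL3}
Y(L)=o(L^3)\qquad\text{as }L\to\infty .
\end{equation}
In Case (b) this is clear, since $\nabla\BU$ is bounded. In Case (a), put $M=1+\sup_{|z|\le2L}|\Bw|$, and let $L\le s\le2L$. Multiplying \eqref{eqw} by $\varphi_s\Bw$ gives
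\[
Y(s)=-\int(\Bw\cdot\nabla)\BU\cdot\Bw\,\varphi_s+\int\Big(\frac12|\Bw|^2u^z+\Pi w^z-\Bw\cdot\partial_z\Bw\Big)\varphi_s' .
\]
By \eqref{press}, there is a constant $C_1$ such that
\[
Y(s)\le C_1(LM^2+M^3)+C_1M\,Y'(s)^{1/2}.
\]
Suppose that $Y(L)>2C_1(LM^2+M^3)$. Then $Y\le2C_1M(Y')^{1/2}$ on $[L,2L]$, that is, $(-1/Y)'\ge(2C_1M)^{-2}$. Integrating over $[L,2L]$ gives $Y(L)\le4C_1^2M^2/L$. In any case, therefore,
\begin{equation}\label{cacc}
Y(L)\le C(LM^2+M^3).
\end{equation}
Since $M=o(L)$, this proves \eqref{oL3}.

\emph{Step 2. The angular momentum lies between its wall values.} Let $h$ be either function in Lemma \ref{lem:h}, and put $Z(L)=\int|\nabla h|^2\varphi_L$. We have $|\nabla h|\le C(1+|\Bw|+|\nabla\Bw|)$. Hence \eqref{PS} and \eqref{oL3} give
\begin{equation}\label{Zup}
Z(L)\le C\big(L+Y(L)\big)\le CL^3 .
\end{equation}
On the other hand, \eqref{PS} shows that
\[
\int_{D_a}h^2|u^z|\le\|h\|_{L^4(D_a)}^2\|u^z\|_{L^2(D_a)}\le C\big(1+\|\nabla\Bw\|_{L^2(D_a)}\big)\|\nabla h\|_{L^2(D_a)}^2 .
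\]
Thus \eqref{eqh}, with $p=2$ and $\varphi=\varphi_L$, yields
\[
Z(L)\le C\big(1+Y'(L)^{1/2}\big)Z'(L).
\]
Suppose that $Z\not\equiv0$. For large $L$, two applications of the Cauchy-Schwarz inequality give
\[
C\log\frac{Z(2L)}{Z(L)}\ge\int_L^{2L}\frac{ds}{1+Y'(s)^{1/2}}\ge\frac{L^2}{L+\big(L\,Y(2L)\big)^{1/2}} .
\]
By \eqref{oL3}, the right side tends to infinity. Hence $Z(2L)\ge16Z(L)$ for all large $L$, which contradicts \eqref{Zup}. So $Z\equiv0$, and $h\equiv0$ by the boundary conditions. We have shown that
\[
\Gamma_1\le\Gamma\le\Gamma_2\qquad\text{in }\Omega .
\]

\emph{Step 3. The Saint-Venant estimate.} By Step 2, $\Bu$ is admissible in $\Omega$. Lemmas \ref{lem:identity}, \ref{lem:coercive} and \ref{lem:slice} give
\[
c_0Y(L)\le\int\cD\varphi_L=\int_{D_{1-L}}\cF-\int_{D_L}\cF\le C\big(Y'(L)+Y'(L)^{3/2}\big).
\]
By Lemma \ref{lem:ode} and \eqref{oL3}, $Y\equiv0$. Since $\Bw$ vanishes on the cylinders, $\Bu\equiv\BU$.
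\end{proof}

\subsection{The half cylinder}

\begin{proof}[Proof of Theorem \ref{th2}]
There are two steps.

\emph{Step 1. Convergence.} Estimate \eqref{cacc} uses the solution only for $|z|\le2L$. Applying it with $L=2$ to axial translates of $\Bu$ shows that $\|\nabla\Bw\|_{L^2(D_a)}$ is bounded for $a\ge6$. By \eqref{eqw} and Lemma \ref{lem:Bog}, the $L^2(D_a)$ norm of $\Pi$ minus its mean over $D_a$ is bounded as well. The local interior and boundary estimates for the Stokes system \cite[Sections IV.4--IV.5]{Gal}, with the usual bootstrap, then bound each derivative of $\Bu$ and of $\nabla P$ uniformly for $z\ge7$.

Let $z_n\to\infty$. A subsequence of $\Bu(r,z+z_n)$ converges in $C^2_{\rm loc}(\overline\Omega)$ to a smooth bounded axisymmetric solution of \eqref{NS}--\eqref{flux} in $\Omega$. By Theorem \ref{th1}, the limit is $\BU$. Hence $\Bw$ and $\nabla\Bw$ tend to zero uniformly as $z\to\infty$. In particular, $X(a)=\|\nabla\Bw\|_{L^2(D_a)}$ tends to zero. Since $A>0$, we also have $f\to1$. So there is $a_0$ such that $\Bu$ is admissible for $z\ge a_0-1$, and $X(a)\le1$ for $a\ge a_0$.

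\emph{Step 2. Exponential decay.} For $a\ge a_0$ and $L>a+1$, apply \eqref{identity} with
\[
\varphi(z)=\min\{1,(z-a+1)^+,(L-z)^+\}.
\]
By \eqref{coer} and \eqref{Fslice},
\[
\int|\nabla\Bw|^2\varphi\le C\big(X(a)^2+X(L)^2\big).
\]
Letting $L\to\infty$, we find that
\[
T(a):=\int|\nabla\Bw|^2\min\{1,(z-a+1)^+\}\,d\Bx\le CX(a)^2=-CT'(a).
\]
Thus $T$ decays exponentially. By \eqref{PS}, so does $\|\Bw\|_{L^2(D_a)}$. Since $\nabla\Bw$ is bounded for large $z$, interpolation gives the pointwise estimate.
\end{proof}

\section{Unsteady flows}\label{sec4}

\subsection{Periodic solutions}

\begin{proof}[Proof of Theorem \ref{th3} (a)]
All norms and integrals are taken over $\Sigma\times(0,\ell)$, and $\varphi\equiv1$.

\emph{Step 1. The angular momentum approaches the interval $[\Gamma_1,\Gamma_2]$.} Let $h$ be either function in Lemma \ref{lem:h}. By \eqref{eqh}, $\|h(t)\|_{L^p}$ is nonincreasing for every $p\ge2$. By \eqref{PS},
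\begin{equation}\label{hL2}
\|h(t)\|_{L^2}\le e^{-\lambda t}\|h(0)\|_{L^2}.
\end{equation}
We pass to the maximum norm by Nash's argument \cite{Nash}. For $g=h^p$ with $p\ge2$, identity \eqref{eqh} with exponent $2p$ gives
\[
\frac d{dt}\|g\|_{L^2}^2\le-2\|\nabla g\|_{L^2}^2 .
\]
Since $g$ vanishes on the cylinders, the Sobolev and H\"older inequalities give $\|g\|_{L^2}^{10/3}\le C\|g\|_{L^1}^{4/3}\|\nabla g\|_{L^2}^2$. As $\|g\|_{L^1}$ is nonincreasing, integration in time shows that
\[
\|h(t+\tau)\|_{L^{2p}}\le\big(C\tau^{-3/2}\big)^{\frac1{2p}}\|h(t)\|_{L^p}\qquad(\tau>0),
\]
with $C$ independent of $p$. Take $p=2^k$ and $\tau=2^{-k}$ for $k=1,2,\dots$ in succession. The product of the constants converges, so
\begin{equation}\label{hinf}
\|h(t+1)\|_{L^\infty}\le C\|h(t)\|_{L^2}\le Ce^{-\lambda t}\|h(0)\|_{L^2}.
\end{equation}

\emph{Step 2. Decay of the energy.} Suppose that $\Bu$ is admissible for all $t\ge t_0$. By \eqref{identity}, \eqref{coer} and \eqref{PS},
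\[
\frac d{dt}\int\cE=-\int\cD\le-\frac{c_0\lambda}{C_0}\int\cE\qquad(t\ge t_0).
\]
With $\kappa=\frac\lambda2\min\{1,c_0/C_0\}$, it follows that
\begin{equation}\label{wdecay}
\|\Bw(t)\|_{L^2}\le(C_0/c_0)^{1/2}e^{-\kappa(t-t_0)}\|\Bw(t_0)\|_{L^2}.
\end{equation}
If $\Gamma_1\le\Gamma\le\Gamma_2$ at $t=0$, then $h\equiv0$ by \eqref{hL2}, and we may take $t_0=0$. This proves the last assertion of (a). For general data and $A>0$, \eqref{hinf} and \eqref{deff} show that $\Bu$ is admissible after a finite time. Then \eqref{wdecay} gives \eqref{decay}.

It remains to treat general data when $A=0$. In this case $|\Gamma-\Gamma_0|$ is the sum of the two functions $h$. It is therefore bounded, and its $L^2$ norm is $O(e^{-\lambda t})$. Identity \eqref{idv} does not require admissibility. Together with \eqref{Wabs} and \eqref{PS}, it gives
\[
\frac12\frac d{dt}\|\Bv\|_{L^2}^2+\frac\lambda2\|\Bv\|_{L^2}^2\le Ce^{-\lambda t}\|\Bv\|_{L^2}.
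\]
Hence $\|\Bv(t)\|_{L^2}\le Ce^{-\lambda t/2}$, and \eqref{decay} follows.
\end{proof}

\subsection{Ancient solutions}

\begin{proof}[Proof of Theorem \ref{th3} (b)]
Let $\bar\Pi(z,t)$ be the mean of $\Pi$ over $\Sigma$. Since $\nabla\Pi$ is bounded, so is $\Pi-\bar\Pi$. Since $w^z$ has zero flux, we may replace $\Pi$ by $\Pi-\bar\Pi$ in \eqref{identity}. The densities in \eqref{eqh}, and those in \eqref{identity} when $\Bu$ is admissible, are then bounded. By approximation, both identities therefore hold for $\varphi=e^{-\varepsilon|z|}$ with $0<\varepsilon<1$. Note that $|\varphi'|=\varepsilon\varphi$ almost everywhere.

\emph{Step 1. Admissibility.} By \eqref{eqh} with $p=2$ and \eqref{PS},
\[
\frac d{dt}\int h^2\varphi+2\int|\nabla h|^2\varphi\le C\varepsilon\int|\nabla h|^2\varphi .
\]
For small $\varepsilon$ this gives $\frac d{dt}\int h^2\varphi\le-\lambda\int h^2\varphi$. The integral is bounded on $(-\infty,0]$, so it vanishes. Thus $\Gamma_1\le\Gamma\le\Gamma_2$ everywhere.

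\emph{Step 2. Conclusion.} Put $E_\varepsilon(t)=\int\cE\varphi$ and $c=c_0\lambda/C_0$. By \eqref{Fbound} and the assumed bounds, $|\cF-\bar\Pi w^z|\le C|\Bw|$. Since $\int\varphi\le C/\varepsilon$, Lemmas \ref{lem:identity} and \ref{lem:coercive} give
\[
E_\varepsilon'+cE_\varepsilon\le C\varepsilon\int|\Bw|\varphi\le C\varepsilon^{1/2}E_\varepsilon^{1/2}\le\frac c2E_\varepsilon+C\varepsilon ,
\]
with $C$ independent of $\varepsilon$. The function $E_\varepsilon$ is bounded on $(-\infty,0]$. Integrating from $-\infty$, we obtain $E_\varepsilon(t)\le C\varepsilon$. Letting $\varepsilon\to0$, monotone convergence gives $\cE\equiv0$. By \eqref{coer}, $\Bu\equiv\BU$.
\end{proof}

\end{document}
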